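# A FRACTAL PHASE FOR COMPETITION INTERFACES IN HIGHER DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We study the competition interface between growing clusters in last-passage percolation on $\mathbb R^d\times\mathbb R$, $d\ge2$, with exponential weights on a Poisson process. If the initial profile is a conical valley, the rescaled interface converges to a deterministic polyhedral set. If it is a conical peak, then inside the rarefaction fan the rescaled interface converges almost surely to a *random fractal*. Its Hausdorff dimension is strictly between $d-1$ and $d$, and it contains no rectifiable curve. The probability that a cluster wins a given direction is a barycentric coordinate of that direction, which extends the uniform law of Ferrari and Kipnis. We make no hypothesis on fluctuations or exponents: the polynomial lower bound needed in the proof is established in every dimension.

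**1. Introduction.** Two clusters growing side by side in the plane are separated by a curve, the competition interface. Derrida and Dickman [11] observed in simulations that its direction is deterministic or random according to the angle of the initial cone. Ferrari, Martin and Pimentel [14] proved this phase transition for exponential last-passage percolation. In the random phase, and for suitable initial data, the direction is described by the uniform law that Ferrari and Kipnis [13] found for a second-class particle. In both phases the rescaled interface is a straight line.

In three or more dimensions the interface is a hypersurface. The planar methods, which rest on the ordering of geodesics or on exact solvability, are no longer available. One may still ask whether the rescaled interface converges, what the limit looks like, and whether anything can be said about its law.

We answer these questions for last-passage percolation among Poisson points with a quadratic cost for motion. This is the model of the randomly forced Burgers equation, studied in the plane by Bakhtin, Cator and Khanin [6]. The phase transition persists in every dimension, but the random phase changes character. Almost every direction of the rarefaction fan is won by one of the clusters, and the boundaries between the resulting sectors are fractal. The transition is therefore also one between a flat and a fractal limit.

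The mechanism is as follows. On a positive proportion of time scales, an unusually heavy path, which we call a *highway*, attracts all geodesics whose directions lie in a small ball. By the van den Berg–Kesten inequality these geodesics then meet, so the ball is a hole in the limiting interface. Holes occur on so many scales that the interface can contain no nearly straight piece.

The main difficulty is to show that highways exist with probability bounded below. This requires fluctuations to grow polynomially. We do not know of a published bound of this kind for light-tailed weights outside the plane, and it has been debated whether one holds in high dimensions; see [4]. To prove it, we use three consecutive highways to change the weight of a long geodesic without moving it elsewhere. The change can be made at so many places that the partial weights along the geodesic cannot stay in a narrow band.

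We now comment on related work. In the plane, the law of the direction for general initial data was described by Cator and Pimentel [10], and the scaling limit of the interface was found by Rahman and Virág [28]. Other planar models are treated in [1, 17, 20, 27]. In higher dimensions, coexistence of competing clusters is known [16], as is straightness of geodesics in Euclidean models [18]. Fractal frontiers were found in a different setting, Poissonian coloring, in [7].

Several of our tools are borrowed. The upper bounds of Section 3 follow the methods of Kesten [21] and Alexander [3], applied from one scale to the next as in [8]; see also [5]. Ehrhard's inequality is used in the spirit of Paouris and Valettas [26]. The idea of deducing coalescence in the upper tail from the van den Berg–Kesten inequality appears in Ganguly, Hegde and Zhang [15]. The passage from holes to dimension bounds adapts Aizenman and Burchard [2] and Koskela and Rohde [22]. Our proofs use shear invariance, so they do not cover lattice models, and they do not identify the dimension.

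Section 2 defines the model and states the results. Section 3 contains point-to-point estimates, and Section 4 proves the fluctuation bound. In Section 5 we construct the holes, and in Section 6 we prove the theorems on the interface.

**2. Definitions and results.**

2.1. *Last-passage percolation and competition interfaces.* Fix $d\ge2$. Let $\mathcal P$ be a Poisson process of rate 1 in $\mathbb R^d\times\mathbb R$ whose points carry i.i.d. exponential weights of mean 1. A *path* from $(x,s)$ to $(y,t)$ is a piecewise linear map $\gamma:[s,t]\to\mathbb R^d$ with these endpoints, together with a finite set of points of $\mathcal P$ on its graph over $(s,t]$. We say that the path *collects* these points. Its weight is

$$W(\gamma)=(\text{sum of collected weights})-\int_s^t|\dot\gamma|^2-g\,(t-s).$$

The *last-passage time* $T(x,s;y,t)$ is the maximal weight of such a path, and a maximizer is a *geodesic*. The constant $g\ge0$ does not affect geodesics. It is chosen so that $\mathbb ET(0,0;0,t)/t\to0$.

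An *initial condition* is a nonempty locally finite set $\mathcal S\subset\mathbb R^d$ of *seeds*. Each seed has a height $\varphi(x)\le C(1+|x|)$ and a type from a finite set. For an integer $n\ge1$, let $\Gamma_n^i$ be the closed set of $y$ for which

$$\max_{x\in\mathcal S}\{\varphi(x)+T(x,0;y,n)\}$$

is attained at a seed of type $i$. A geodesic from a maximizing seed is called an *optimal path*. The *competition interface* $I_n$ is the set of points lying in at least two of the $\Gamma_n^i$.

Type $i$ *wins* the direction $v\in\mathbb R^d$ if $v$ has a neighborhood $O$ with $nO\subset\Gamma_n^i\setminus I_n$ for all large $n$. These directions form an open set $V_i$, the *sector* of type $i$. The *rarefaction fan* is the open convex set

$$\mathcal R=\{v:\text{ for some }\varepsilon>0,\ \varphi(x)+2v\cdot x\le-\varepsilon|x|\text{ for all but finitely many }x\in\mathcal S\}.$$

If $\mathcal S$ is finite, then $\mathcal R=\mathbb R^d$. Put $\Sigma=\mathcal R\setminus\bigcup_iV_i$, and write $\dim$ for Hausdorff dimension.

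THEOREM 1. *There is $\delta=\delta(d)>0$ such that, for every initial condition, the following hold almost surely.*

(a) *$\operatorname{dist}(v,I_n/n)\to0$ for every $v\in\Sigma$. Thus $I_n/n$ converges to $\Sigma$ in $\mathcal R$, in the sense of Kuratowski.*

(b) *$\dim\Sigma\le d-\delta$.*

(c) *Every compact connected subset of $\Sigma$ with more than one point has dimension at least $1+\delta$.*

(d) *If an open convex set $O\subset\mathcal R$ meets two sectors, then $\dim(\Sigma\cap O)\ge d-1+\delta$.*

To exhibit the phase transition, let $v_0,\dots,v_d$ be the vertices of a nondegenerate simplex with interior $\Delta$. Take $\mathcal S=\mathbb Z^d+\zeta$, where $\zeta$ is uniform on $[0,1]^d$ and independent of $\mathcal P$. Consider the profiles

$$\varphi_{\rm valley}(x)=\max_i(-2v_i\cdot x),\qquad\varphi_{\rm peak}(x)=\min_i(-2v_i\cdot x).$$

In each case the type of a seed is the index attaining the extremum.

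THEOREM 2. (a) *For $\varphi_{\rm valley}$, almost surely $V_i$ is the set of $v$ whose unique farthest vertex is $v_i$, and $I_n/n$ converges to the union of the boundaries of these polyhedra.*

(b) *For $\varphi_{\rm peak}$ we have $\mathcal R=\Delta$. Almost surely every sector meets $\Delta$, and*

$$d-1+\delta\le\dim\Sigma\le d-\delta.$$

(c) *For $\varphi_{\rm peak}$, if $v=\sum_i\lambda_iv_i\in\Delta$ with $\sum_i\lambda_i=1$, then $\mathbb P(v\in V_i)=\lambda_i$.*

The analogue of (c) for $d=1$ says that the direction of the interface is uniform on the fan, as in [13, 14].

2.2. *Fluctuations.* The *excess* of a path from $(x,s)$ to $(y,t)$ is

$$A(\gamma)=W(\gamma)+|x-y|^2/(t-s).$$

For $z=(x,y)\in\mathbb R^{2d}$, let $A_t(z)$ be the maximal excess from $(x,0)$ to $(y,t)$. The shears $(x,s)\mapsto(x+a+bs,s)$ preserve excesses and the law of $\mathcal P$. Hence $A_t$ is a stationary field on $\mathbb R^{2d}$. For $\theta>0$ put

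$$F_t(\theta)=\sup_z\{A_t(z)-\theta|z|^2/t\},\qquad X_t(\theta)=\sup_z\{|A_t(z)|-\theta|z|^2/t\},$$

and write $F_t=F_t(1)$, $X_t=X_t(1)$. The same quantities are defined in any *slab* $\mathbb R^d\times(s,s+t]$. By superadditivity, $m(t):=-\mathbb EA_t(0)\ge0$. With $q=2d+4$, define

$$\tau(t)=\sup_{0<s\le t}\max\{1,\ m(s),\ \|F_s^+\|_q\}.$$

PROPOSITION 2.1. *There are $a,c>0$, depending only on $d$, such that $\tau(t)\ge ct^a$ for all $t\ge1$.*

This is proved in Section 4. Throughout, $c$ and $C$ denote positive constants that may change from line to line. They depend only on $d$, and on the exponent $p$ when one is present, unless stated otherwise.

**3. Point-to-point estimates.**

3.1. *Basic inequalities.* If a path is cut into pieces $\gamma_j$, then $A(\gamma)\le\sum_jA(\gamma_j)$, with equality when the cut points lie on the chord. We also use repeatedly that

$$\mathbb EA_s(z)^-=m(s)+\mathbb EA_s(0)^+\le2\tau(t),\qquad s\le t.\tag{3.1}$$

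LEMMA 3.1. *Let $\xi$ be a continuous stationary field on $\mathbb R^{2d}$, and $\xi^*(\theta)=\sup_z\{\xi(z)-\theta|z|^2\}$. For $0<\theta'\le\theta$ and $u\in\mathbb R$,*

$$\mathbb P(\xi^*(\theta')>u)\le(9\theta/\theta')^d\,\mathbb P(\xi^*(\theta)>u).$$

PROOF. The event $\xi^*(\theta)>u$ says that $0$ lies in the union $D_\theta$ of the open balls with center $z$ and radius $((\xi(z)-u)/\theta)^{1/2}$, over all $z$ with $\xi(z)>u$. By monotone convergence we may keep only those $z$ with $\xi(z)$ below a fixed level, so that the radii are bounded. By the Vitali covering lemma, the volume of $D_{\theta'}$ in a cube is at most $(3\sqrt{\theta/\theta'})^{2d}$ times the volume of $D_\theta$ within bounded distance of the cube. Take expectations and let the cube grow. □

Consider finite sequences of points of $\mathcal P$ with increasing times, started from a fixed point. Denote their weights by $w_j$ and their increments by $(\Delta x_j,\Delta s_j)$. By the Mecke formula, for large $\lambda$,

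$$\mathbb E\sum_{\text{sequences}}\exp\sum_j\Big(\frac{w_j}2-\frac{|\Delta x_j|^2}{2\Delta s_j}-\lambda\Delta s_j\Big)=\sum_{k\ge0}\Big(2\int_0^\infty(2\pi s)^{d/2}e^{-\lambda s}ds\Big)^k<\infty.\tag{3.2}$$

So $g$ is finite, and in bounded time only finitely many sequences have weight above a given level. Hence geodesics exist and $A_t$ is continuous. Since the weights have a density, geodesics between deterministic points or points of $\mathcal P$ are a.s. unique.

Starting (3.2) at $(0,-t)$ gives $\mathbb Ee^{F_t(3)/2}\le Ce^{2\lambda t}$. Also $A_t\ge-gt$. By Lemma 3.1, every $X_t(\theta)$ has all moments, bounded uniformly for bounded $t$.

Let $\Phi$ be the standard normal distribution function.

LEMMA 3.2. *Let $Y$ be $A_t(0)$ or $F_t(\theta)$. Then $u\mapsto\Phi^{-1}(\mathbb P(Y\le u))$ is concave. Consequently, for $b>0$ and $D\ge1$,*

$$\mathbb P(Y>\mathbb EY+Db)\ge\mathbb P(Y>\mathbb EY+b)^{C(D)}.\tag{3.3}$$

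PROOF. By monotone convergence we may keep only the points in a bounded box. Divide the box into small cubical cells of volume $\varepsilon$. At the center of each cell put the weight $(-\log(1-\Phi(G))+\log\varepsilon)^+$, using independent standard Gaussians $G$. As $\varepsilon\to0$ the positive weights converge in law to $\mathcal P$, and the corresponding variable $Y_\varepsilon$ converges in law to $Y$.

Each weight is a convex function of its Gaussian, so $Y_\varepsilon$ is a convex function of the Gaussian vector. Ehrhard's inequality [12] states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. Applied to the sets $\{Y_\varepsilon\le u\}$, it gives the first claim.

Thus $Y$ has the law of a convex nondecreasing function of one Gaussian, and $\mathbb P(Y\le\mathbb EY)\ge1/2$ by Jensen's inequality. Now (3.3) follows from concavity and from $1-\Phi(Dx)\ge(1-\Phi(x))^{C(D)}$ for $x\ge0$. □

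We use two correlation inequalities for increasing events $E,E'$ of a marked Poisson process. The Harris inequality is $\mathbb P(E\cap E')\ge\mathbb P(E)\mathbb P(E')$ [23]. The BK inequality says that the probability that $E$ and $E'$ are guaranteed by disjoint finite sets of points is at most $\mathbb P(E)\mathbb P(E')$ [9]. It extends from bounded regions to slabs by monotone convergence.

3.2. *Upper bounds.* For $p\ge6(4d+1)$ define

$$\sigma(t)=\sup_{0<s\le t}\max\{1,\|X_s\|_p\}\ \ge\ \tau(t).$$

LEMMA 3.3. *Cut $(0,nt]$ into $n\ge2$ slabs of length $t$. Let $Z_j$ be the variable $X_t(1/(8n^2))$ of the $j$th slab, and $Z=\max_jZ_j$.*

(i) *$|A_{nt}(0)|\le\sum_jZ_j$.*

(ii) *Replacing the $j$th slab by one with variable $Z_j'$ changes $A_{nt}(0)$ by at most $6\max(Z,Z_j')$.*

(iii) *For all real $b,u$,*

$$\mathbb P\Big(\sup_z\Big\{|A_{nt}(z)-b|-\frac{|z|^2}{nt}\Big\}>u\Big)\le Cn^{2d}\,\mathbb P\big(|A_{nt}(0)-b|+CZ>u\big).$$

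PROOF. Let $x_0,\dots,x_n$ be the positions at multiples of $t$ of the geodesic with endpoints $z$. Put $\rho=|z|^2/t$ and $\mathcal E=\sum_j|x_j-x_{j-1}|^2/t$, and let $A^j$ be the excess field of slab $j$. Since $|x_j|^2/t\le2\rho+2n\mathcal E$,

$$|A^j(x_{j-1},x_j)|\le Z_j+\rho/(2n^2)+\mathcal E/(2n).$$

So the passage time is at most $\sum Z_j+\rho/(2n)-\mathcal E/2$. Passing through points of the chord shows that it is at least $-\sum Z_j-3\rho/n$. This gives (i), and also

$$\mathcal E\le4nZ+7\rho/n,\qquad|A^j(x_{j-1},x_j)|\le3Z+\rho.$$

Using the positions of one geodesic in the other environment gives (ii).

Next, change the endpoints from $z$ to $0$, or from $0$ to $z$, keeping the interior positions of the geodesic. The excesses of the two end slabs change by at most $C(Z+\rho)$, and $\mathcal E$ changes by at most $\mathcal E/n+(n+1)\rho$. Hence

$$|A_{nt}(z)-A_{nt}(0)|\le CZ+Cn^2|z|^2/(nt).$$

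Lemma 3.1 now gives (iii). □

Lemma 3.1 also gives

$$\mathbb P(Z_j>u)\le Cn^{2d}\,\mathbb P(X_t>u).\tag{3.4}$$

PROPOSITION 3.1. *For $0<t\le t'$ we have $\sigma(t')\le C(t'/t)^{2/3}\sigma(t)$.*

PROOF. Reveal the slabs one at a time. Burkholder's inequality, Lemma 3.3(ii) and (3.4) give

$$\|A_{nt}(0)+m(nt)\|_p\le Cn^{1/2+(2d+1)/p}\sigma(t).$$

Let $\tilde X_s=\sup_z\{|A_s(z)+m(s)|-|z|^2/s\}$. By Lemma 3.3(iii), $\|\tilde X_{nt}\|_p\le Cn^{2/3}\sigma(t)$.

Cutting a geodesic at its middle time shows that $m(2s)\ge2m(s)-2\mathbb E\tilde X_s$. Since $m(s)/s\to0$, iteration gives

$$m(nt)\le\sum_{i\ge0}2^{-i}\,\mathbb E\tilde X_{2^int}\le Cn^{2/3}\sigma(t).$$

Thus $\|X_{nt}\|_p\le Cn^{2/3}\sigma(t)$. For $s\in(t,t']$, apply this with $n=\lceil s/t\rceil$ and slabs of length $s/n$. □

3.3. *Highways.* Fix $\eta=1/200$ and an absolute constant $\kappa\le1/5000$, small enough for Lemma 5.1 below. Put

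$$G_t(u)=\mathbb P(F_t(1/\kappa)>u).$$

For a path $\gamma$ crossing a slab of length $t$ with endpoints $z$, let

$$e(\gamma)=A(\gamma)-\kappa|z|^2/t.$$

Let $H_t(u)$ be the event that $F_t(1/\kappa)>u$, that $F_t(\kappa)\le(1+\eta)u$, and that any two paths with $e>0.9u$ collect a common point. On this event, a path attaining $F_t(1/\kappa)$ is called the *highway*. Its excess exceeds $u$, and by the first two conditions its endpoints $z$ satisfy

$$|z|^2/t\le2\kappa\eta u.\tag{3.5}$$

LEMMA 3.4. *There are constants $Q_0,\beta$ such that for every $u_0\ge Q_0\tau(t)$ there is $u\ge u_0$ with*

$$G_t(u)\ge(u_0/u)^\beta G_t(u_0)\qquad\text{and}\qquad\mathbb P(H_t(u))\ge G_t(u)/2.$$

PROOF. Write $G=G_t$ and $B=(9/\kappa^2)^d$, so that $\mathbb P(F_t(\kappa)>u)\le BG(u)$ by Lemma 3.1. Let $u$ be the first of the levels $u_0(1+\eta)^j$, $j\ge0$, with $G((1+\eta)u)\le G(u)/(4B)$. It exists because all moments are finite. The first claim then holds with $\beta=\log(4B)/\log(1+\eta)$.

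By the BK inequality,

$$\mathbb P(H_t(u))\ge\tfrac34G(u)-B^2G(0.9u)^2.$$

Write $G(u)=1-\Phi(x)$. Since $G(u/2)\le1/2$, the concavity in Lemma 3.2 gives $G(0.9u)\le1-\Phi(0.8x)$. Now $(1-\Phi(0.8x))^2/(1-\Phi(x))\to0$ as $x\to\infty$, and $G(u)\le1/Q_0$. The second claim follows for large $Q_0$. □

The next lemma produces heavy paths at any scale where $\tau$ has recently grown.

LEMMA 3.5. *Suppose that $n\ge2$, $\tau(t/n)\le\tau(t)/640$ and $\tau(2t)\le1.7\tau(t)$. Then there is $\lambda\ge1$ such that, for all $Q\ge1$,*

$$\mathbb P\big(A_{2t}(0)>Q\lambda\tau(2t)\big)\ge(n\lambda)^{-C_Q},$$

*where $C_Q$ depends only on $Q$ and $d$.*

PROOF. Write $\tau=\tau(t)$. We first find $s\le t$ such that, with $s'=s+t/n$,

$$\|(F_s+m(s'))^+\|_q\ge\tau/10.$$

This is clear if $\|F_s^+\|_q\ge0.99\tau$ for some $s\le t$. Otherwise $m(s')\ge0.99\tau$ for some $s'\in(t/n,t]$. Cutting at the middle time gives $\mathbb EF_s\ge-m(2s)/2\ge-0.85\tau$, and the bound holds again.

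Consequently $\mathbb P(F_s+m(s')>\lambda\tau/40)\ge\lambda^{-q-1}$ for some $\lambda\ge1$. By Lemma 3.1, the same event with $F_s(4n)$ in place of $F_s$ has probability at least $cn^{-d}\lambda^{-q-1}$.

Attach a slab of length $t/(2n)$ on each side, and join the endpoints of the path attaining $F_s(4n)$ to the origin by geodesics. The penalty $4n|z|^2/s$ covers the cost of the three chords. By independence and (3.1), the two new excesses have sum at least $-8\tau(t/n)\ge-\tau/80$ with conditional probability at least $1/2$. Hence

$$\mathbb P\big(A_{s'}(0)>\mathbb EA_{s'}(0)+\lambda\tau/80\big)\ge cn^{-d}\lambda^{-q-1}.$$

Apply (3.3) with $D$ a large multiple of $Q$. Finally extend from time $s'$ to time $2t$, which loses at most $4\tau(2t)$ with probability at least $1/2$. □

**4. Proof of the fluctuation bound.** Lemma 3.5 turns growth of $\tau$ by a fixed factor over a time ratio $n$ into a highway of probability $n^{-C}$. We show that such a highway forces growth by a factor $\log n$ over a time ratio $n^C$. For large $n$ these two implications sustain each other.

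4.1. *Steps in bounded sequences.* Write $\operatorname{osc}S=\max S-\min S$.

LEMMA 4.1. *Let $M=4^L$ and let $S=(S_1,\dots,S_M)$ be a random vector. Let $b>0$. Suppose that for at least $M/2$ indices $i$ there is a coupling $(S,S')$ of two copies of this vector such that, with probability at least $\varepsilon$,*

$$\operatorname{osc}S\le Rb,\qquad\operatorname{osc}S'\le Rb,\qquad S_j'-S_j=D\,\mathbf 1\{j\ge i\}\ \text{ for all }j\text{ and some }D\ge b.$$

*Then $L\le C(1+R+\log(1/\varepsilon))$.*

PROOF. Divide $\{1,\dots,M\}$ repeatedly into four equal intervals. Call a child interval *low* if the maximum of $S$ over it is at least $b/2$ below the maximum over its parent. Call an interval *uneven* if it has a low child. Let $l(i)$ and $k(i)$ count the low and the uneven intervals containing $i$.

For fixed $S$ and uniform $i$, an uneven interval leads to a low child with probability at least $1/4$. So the average of $(8/7)^{k(i)}2^{-l(i)}$ is at most 1. If $\operatorname{osc}S\le Rb$, then $l(i)\le2R$ for all $i$. In that case the proportion of $i$ with $k(i)\ge L/6$ is at most $4^R(7/8)^{L/6}$.

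For large $L$, at least $3M/4$ indices lie in the second or third child of at least $L/3$ intervals. Take such an $i$ for which the coupling exists, and one of these intervals. On the stated event, the maximum over the last child minus the maximum over the first differs by $D\ge b$ between $S$ and $S'$. So the interval is uneven for $S$ or for $S'$, and $k(i)\ge L/6$ for one of the two vectors. Summing over $i$ gives $\varepsilon/4\le2\cdot4^R(7/8)^{L/6}$. □

4.2. *Inserting a step in a geodesic.* We need a bound of greedy lattice animal type; compare [24].

LEMMA 4.2. *Cut the geodesic from $(0,0)$ to $(0,nt)$ into pieces $\gamma_1,\dots,\gamma_n$ of duration $t$. Then $\mathbb E\sum_jA(\gamma_j)^+\le Cn\tau(t)$.*

PROOF. Use $x_j$, $A^j$ and $\mathcal E$ as in Lemma 3.3, and put $\tau=\tau(t)$, $\ell=\sqrt{t\tau}$. For $b\in\mathbb Z^d$ let

$$\xi_{j,b}=\tau^{-1}\sup_z\{A^j(z)-|z-(\ell b,\ell b)|^2/(8t)\}.$$

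Then $\mathbb P(\xi_{j,b}>u)\le Cu^{-q}$. If $b_j$ is the lattice point nearest to $x_{j-1}/\ell$, then

$$\sum_jA(\gamma_j)^+\le\tau\sum_j\xi_{j,b_j}^++Cn\tau+\mathcal E/4.$$

Consider sequences of $r\ge0$ sites $(j,b)$ with increasing $j$ and $\xi_{j,b}>2^k$. Let $\Lambda$ be the $\ell^1$ length of such a sequence, started from $(0,0)$, and let $Y_k$ be the supremum of $r-4^{-k}\Lambda$ over all of them. Different slabs are independent, so for $k\ge k_0$,

$$\mathbb Ee^{Y_k}\le\sum_{r\ge0}\big(C2^{-kq}4^{k(d+1)}\big)^r\le1+C4^{-k}.$$

Subsequences of the sites $(j,b_j)$ have $\Lambda\le C(n+\mathcal E/\tau)$. Therefore

$$\sum_j\xi_{j,b_j}^+\le2^{k_0}n+\sum_{k\ge k_0}2^kY_k+C2^{-k_0}(n+\mathcal E/\tau).$$

For a large constant $k_0$ we obtain $\sum_jA(\gamma_j)^+\le Cn\tau+\tau\sum_k2^kY_k+\mathcal E/2$. Finally $\mathcal E\le\sum_jA(\gamma_j)^++A_{nt}(0)^-$, and $\mathbb EA_{nt}(0)^-\le2n\tau$ by (3.1). Rearrange and take expectations. □

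PROPOSITION 4.1. *There is a constant $Q_1\ge Q_0$ with the following property. If $u\ge Q_1\tau(t)$ and $\mathbb P(H_t(u))\ge G_t(u)/2$, then for every integer $L\ge1$,*

$$\tau(7\cdot4^Lt)\ge u\big(cL-\log(1/G_t(u))-1\big).$$

PROOF. We may assume $L\ge2$. Put $M=4^L$, $G=G_t(u)$ and $\tau'=\tau(7Mt)$. Let $T$ be the passage time from $(0,0)$ to $(0,7Mt)$, and $S_j$ the weight of the geodesic up to time $7jt$. We verify the hypothesis of Lemma 4.1.

*Step 1: the environment outside a block.* Fix $1<i<M$, and let $\mathcal O$ be the environment outside the block $(7(i-1)t,7it]$. Let $f(x)$ be the passage time from the start to position $x$ at the beginning of the block. Let $\tilde f(y)$ be the passage time from position $y$ at the end of the block to the finish. Put

$$\Psi(x,y)=f(x)+\tilde f(y)-|x-y|^2/(7t),\qquad\Psi_0=\max\Psi.$$

Then $T$ is the maximum over $z$ of $\Psi(z)$ plus the excess field of the block at $z$. By Lemma 4.2, $\mathbb E(T-\Psi_0)^+\le C\tau(t)$ for at least $M/2$ indices $i$. Fix one of them.

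Define

$$U=\max_{0\le j\le M}\sup_yT(0,0;y,7jt),\qquad U'=\max_{0\le j\le M}\sup_yT(y,7jt;0,7Mt),$$

where a path of duration zero has weight 0. Stop at the first $j$ at which the supremum in $U$ exceeds $b+4\tau'$, and continue by a geodesic to the same position at time $7Mt$. By (3.1) this gives $\mathbb P(U>b+4\tau')\le2\mathbb P(F_{7Mt}>b)$. The same bound holds for $U'$.

By Markov's inequality, for large constants $C_2$ and $Q_1$, the following hold with probability at least $1/2$:

$$\mathbb P(T>\Psi_0+u\mid\mathcal O)\le\tfrac1{64},\qquad\mathbb P(U+U'-T>C_2\tau'\mid\mathcal O)\le\tfrac14.\tag{4.1}$$

Condition on such an $\mathcal O$. Inside the block, use sheared coordinates in which $\Psi$ is maximal at $(0,0)$. The shear changes weights by affine functions of the two endpoints, which we absorb in $f$ and $\tilde f$. From $\Psi(x,0)+\Psi(0,y)\le2\Psi_0$ we get

$$f(x)+\tilde f(y)\le\Psi_0+(|x|^2+|y|^2)/(7t).\tag{4.2}$$

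*Step 2: the coupling.* The block consists of seven slabs $\omega=(\omega_1,\dots,\omega_7)$ of length $t$. Let $\omega'$ be obtained by replacing $\omega_4$ with an independent copy $\omega_4'$. This defines the coupling $(S,S')$. Consider the following event.

- $H_t(u)$ holds in $\omega_2$, $\omega_4'$ and $\omega_6$. Call the highways $\pi_2,\pi_4,\pi_6$, and let $\pi_j$ run from $a_j$ to $b_j$.
- In $\omega_1,\omega_3,\omega_4,\omega_5,\omega_7$ we have $F_t(\kappa)\le\eta u$.
- In these five slabs the excess field is at least $-\eta u$ at $(0,a_2)$, $(b_2,a_4)$, $(a_4,b_4)$, $(b_4,a_6)$, $(b_6,0)$, respectively.

By independence, Lemma 3.1 and (3.1), this event has probability at least $G^3/16$ when $Q_1$ is large. Let $k=2$ for $\omega$ and $k=3$ for $\omega'$, so that $k$ counts the highways. Passing through the listed points and using (3.5), we find in each environment

$$T\ge\Psi_0+(k-6\eta)u.\tag{4.3}$$

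Suppose that in one of the two environments the geodesic collects no point of any of its $k$ highways. Then $\{T>\Psi_0+u\}$ occurs disjointly from the events $\{F_t(1/\kappa)>u\}$ in the highway slabs. By the BK inequality and (4.1), this part of our event has probability at most $G^3/64$ for each environment. Discard both parts. What remains has probability at least $G^3/32$, and we work on it.

*Step 3: the two geodesics agree outside the block.* Take either environment. Let $x_0,\dots,x_7$ be the positions of its geodesic at the slab boundaries, and $\gamma_l$ its piece in slab $l$. Put $z_l=(x_{l-1},x_l)$ and $Y=\sum_l|x_l|^2/t$. We have

$$e(\gamma_l)\le(1+\eta)u\ \text{ in highway slabs},\qquad e(\gamma_l)\le\eta u\ \text{ in the others}.\tag{4.4}$$

For some $j\in\{2,4,6\}$, the paths $\gamma_j$ and $\pi_j$ collect a common point. Exchange their parts after that point. This gives paths from $x_{j-1}$ to $b_j$ and from $a_j$ to $x_j$ with the same total weight, each with $e\le(1+\eta)u$. Use

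$$|x-b|^2\ge(1-2\kappa)|x|^2-\frac{|b|^2}{2\kappa},\qquad W(\pi_j)\ge u+\Big(\frac1\kappa-2\Big)\frac{|a_j|^2+|b_j|^2}t.$$

The terms in $a_j,b_j$ then have a favorable sign, and we get

$$W(\gamma_j)\le(1+2\eta)u-(1-3\kappa)|z_j|^2/t.$$

Together with (4.2) and (4.4), this gives

$$T-\Psi_0\le(k+8\eta)u+4\kappa Y-\frac Dt+\frac{|x_0|^2+|x_7|^2}{7t},\qquad D=|z_j|^2+\sum_{l\ne j}|x_l-x_{l-1}|^2.$$

The sum $D$ consists of two groups of at most six squares, linking $x_0$ to $0$ and $0$ to $x_7$. By Cauchy–Schwarz, $|x_0|^2+|x_7|^2\le6D$ and $tY\le48D$. Comparing with (4.3), we obtain $(1/336-4\kappa)Y\le14\eta u$, and so $2\kappa Y\le3\eta u$.

Since $\Psi\le\Psi_0$, we have $\sum_lA(\gamma_l)\ge T-\Psi_0$. Thus $\sum_le(\gamma_l)\ge(k-9\eta)u$. By (4.4), both $e(\gamma_2)$ and $e(\gamma_6)$ are at least $(1-15\eta)u>0.9u$.

This holds in both environments, and they share the slabs $\omega_2$ and $\omega_6$. So the two geodesics collect a common point in each of these slabs. By uniqueness of geodesics, they coincide before the first of these points and after the second. Also

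$$T-\Psi_0\le\sum_lA(\gamma_l)\le(k+10\eta)u.\tag{4.5}$$

By (4.3) and (4.5), $S'-S$ is a step at $i$ of size between $u/2$ and $2u$.

*Step 4: the oscillation.* Let $z=(x_0,x_7)$ for the geodesic of $\omega$. By (4.3) and (4.5), its excess across the block lies in $[u,3u]$, and $\Psi(z)\ge\Psi_0-u$.

By (4.1) and (3.1), there exists a configuration $\omega^0$ of the block for which

$$T^0\le\Psi_0+u,\qquad U^0+U'^0-T^0\le C_2\tau',$$

and whose excess field at $z$ is at least $-u$. That value is at most $T^0-\Psi(z)\le2u$.

Reroute the geodesic of $\omega$ optimally through $\omega^0$, keeping $z$ fixed. The new path has weight at least $T^0-3u$. Hence its partial weights lie in $[T^0-3u-U'^0,\,U^0]$. They differ from $S$ by a step of size at most $4u$. So both $S$ and $S'$ have oscillation at most $C_2\tau'+9u$.

Lemma 4.1 now applies with $b=u/2$, $R=2C_2\tau'/u+18$ and $\varepsilon=G^3/64$. □

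4.3. *Polynomial growth.*

PROOF OF PROPOSITION 2.1. First, $\tau$ is unbounded. Indeed, pass from $(0,0)$ to $(0,2t+1)$ through the heaviest point of $\{|x|\le\sqrt t\}\times(t,t+1]$, staying at its position during that unit of time. If $w_t$ is its weight, then $0\ge\mathbb Ew_t-g-2-2m(t)$, and $\mathbb Ew_t\to\infty$.

Let $n$ be a large power of 2. Define $b$ by $n^b=640$, and put $\psi(t)=\tau(t)/t^b$. Call a power of two $t\ge1$ *high* if $\psi(s)\le\psi(t)$ for all powers of two $s\in[t/n,t]$. Call it a *peak* if in addition $\tau(2t)\le1.7\tau(t)$.

If $t$ is high but not a peak, then $\psi(2t)>\psi(t)$, so $2t$ is high. Since $\tau(t)\le Ct^{2/3}$ and $2^{2/3}<1.7$, repeated doubling leads from any high time to a peak.

High times exist. Choose a power of two $t_1$ with $\tau(t_1)\ge640^2\tau(1)$, and take $n\ge t_1$. Then $\psi(t_1)\ge640\tau(1)\ge\psi(s)$ for $s\in[1/n,1]$. So the maximizer of $\psi$ over the powers of two in $[1,t_1]$ is high.

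Let $t$ be a peak. Apply Lemma 3.5 with $Q=Q_1$, and then Lemma 3.4 at time $2t$. We obtain a level $u=\mu\tau(t)\ge Q_1\tau(2t)$ with

$$\mathbb P(H_{2t}(u))\ge G_{2t}(u)/2,\qquad G_{2t}(u)\ge(n\mu)^{-C}.\tag{4.6}$$

Proposition 4.1 with $L=\lceil C\log(n\mu)\rceil$ gives

$$\tau\big((n\mu)^{C_3}t\big)\ge\mu\,\tau(t)\log n,$$

where $C_3$ does not depend on $n$. Let $J=\lceil C_3\log(n\mu)/\log n\rceil$. If $n$ is large, then $640^J\le640^{C_3+1}\mu^{C_3b}\le\mu\log n$. Hence $\psi(n^Jt)\ge\psi(t)$. Fix such an $n$.

The first power of two $t'>t$ with $\psi(t')\ge\psi(t)$ is high, and $t'\le n^Jt$. By Proposition 3.1, $G_{2t}(u)\le(C_pt/\mu)^p$ for every large $p$. With (4.6) this gives $\mu\le Ct^2$, so $t'\le Ct^C$. From $t'$ to the next peak, $\psi$ increases along powers of two.

By induction, for every large $s$ there is $t\in[cs^{1/C},s]$ with $\psi(t)\ge c$. Then $\tau(s)\ge\tau(t)\ge cs^{b/C}$. □

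4.4. *Good scales.* From now on $a$ is the exponent of Proposition 2.1. We fix $p$ large enough, depending only on $d$, for the requirements that appear below.

PROPOSITION 4.2. *There is a set $\mathcal K\subset\mathbb N$ with the following properties.*

(i) *For every $Q\ge1$, $\inf_{k\in\mathcal K}\mathbb P\big(A_{2^k}(0)>Q\sigma(2^k)\big)>0$.*

(ii) *For every large integer $H$ there are $k_1<k_2<\cdots$ in $\mathcal K$ with $k_{l+1}-k_l\ge H$, and with $k_l\le6Hl/a$ for all large $l$.*

PROOF. Call $t=2^k$ a *record* if $\sigma(t/n)\le n^{-a/2}\sigma(t)$ for all powers of two $n\le t$. We claim that $\tau(t)\ge c\sigma(t)$ at every large record.

Write $\sigma=\sigma(t)$, and choose $s\le t$ with $\|X_s\|_p\ge\sigma/2$. Cut $(0,s]$ into $n$ slabs. Rosenthal's inequality for i.i.d. nonnegative variables states that $\|\sum Z_j\|_p\le C(n\mathbb EZ_1+n^{1/p}\|Z_1\|_p)$. With Lemma 3.3(i), (iii) and (3.4), it gives

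$$\sigma/2\le Cn^{4d+1}\,\mathbb EX_{s/n}+Cn^{(4d+1)/p-a/2}\sigma.$$

For a large constant $n$ the last term is at most $\sigma/4$. So $\mathbb EX_{s'}\ge c\sigma$ for some $s'\le t$. By the Paley–Zygmund inequality, $\mathbb P(X_{s'}>2c_1\sigma)\ge c_1$ for some $c_1>0$.

Apply Lemma 3.3(iii) again, to $(0,s']$ and with a new $n$. Using (3.4), we get

$$\mathbb P(|A_{s'}(0)|>c_1\sigma)\ge cn^{-2d}-Cn^{2d+1-ap/2}.$$

This is positive for a large constant $n$. Since $\mathbb E|A_{s'}(0)|\le3\tau(t)$, the claim follows.

By Proposition 3.1, at a large record we have $\tau(2^jt)\le C2^{2j/3}\tau(t)$ for all $j\ge0$. So for some $j\le j_0$, with $j_0$ constant, the time $t'=2^jt$ satisfies $\tau(2t')\le1.7\tau(t')$. The claim also gives $\tau(t'/n)\le\tau(t')/640$ for a constant $n$, and $\sigma(2t')\le C\tau(2t')$.

Thus Lemma 3.5 applies at $t'$. Compare its case $Q=1$ with the bound $C\lambda^{-p}$ given by Markov's inequality. As $p$ is large, $\lambda$ is bounded. Hence (i) holds for the set $\mathcal K$ of the numbers $\log_2(2t')$.

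The running maximum of $\log_2\sigma(2^k)-ak/2$ is at least $ak/2-C$ by Proposition 2.1, and it increases only at records. Choose records greedily, with exponents at least $2H$ apart. For large $H$, Proposition 3.1 shows that the running maximum grows by at most $2H$ from one chosen record to the next. So the $l$th exponent is at most $4Hl/a+C$. Shifting each exponent by at most $j_0+1$ gives (ii). □

**5. Holes in the set of directions.**

5.1. *Highways create holes.* Let $Q\ge1/\kappa$ be a large constant, and let $k\in\mathcal K$. Apply Lemma 3.4 with $t=2^k$ and $u_0=Q\sigma(2^k)$, and call the resulting level $u_k$. We have $G_t(u_k)\le(\sigma(t)/u_k)^p$ and $p>\beta$. So Proposition 4.2(i) shows that $u_k/u_0$ is bounded, and hence $G_t(u_k)\ge c$. Put

$$r_k=(\sigma(2^k)/2^k)^{1/2},\qquad b_i=\max(2^{5i/6},2^{-i/6}).$$

Slab $j$ now means $(2^j,2^{j+1}]$, for $j\ge0$. Let $E(k,v)$ be the event that, in coordinates sheared so that the ray $x=vs$ is the time axis:

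- in slab $k$, the event $H_{2^k}(u_k)$ holds and $X_{2^k}(\kappa)\le2u_k$;
- in every slab $j\ne k$, $X_{2^j}(\kappa2^{-|j-k|})\le\kappa b_{j-k}u_k$.

By Lemma 3.1 and Proposition 3.1,

$$\mathbb P(\text{the condition on slab }j\ne k\text{ fails})\le CQ^{-p}\,2^{(d-p/6)|j-k|}.\tag{5.1}$$

In slab $k$, the event $H_{2^k}(u_k)$ already gives the required upper bound on the excess field. Failure of the lower bound is a decreasing event, of probability at most $1/4$ for large $Q$. By the Harris inequality, its intersection with $\{F_{2^k}(1/\kappa)>u_k\}$ has probability at most $G_{2^k}(u_k)/4$. Slabs are independent, so

$$\mathbb P(E(k,v))\ge c.\tag{5.2}$$

LEMMA 5.1. *There is an absolute constant $J$ such that the following holds on $E(k,v)$, for $k\ge J$. Consider geodesics $\gamma$ with $|\gamma(1)-v|\le2^{k/6}$, and with $|2^{-K}\gamma(2^K)-v|\le r_k$ for some $K\ge k+J$. Any two of them collect a common point.*

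PROOF. Constants in this proof are absolute, and do not depend on $\kappa$. Write $t=2^k$, $u=u_k$ and $\ell=\sqrt{ut}$. For one such geodesic, shear along $v'=2^{-K}\gamma(2^K)$ and put $x_j=\gamma(2^j)-2^jv'$, so that $x_K=0$. Since $|v-v'|^2t\le\kappa u$, the excess fields in these coordinates satisfy

$$|A^j(z)|\le2\kappa b_{j-k}u+2\kappa|z|^2/2^j,\qquad j\ne k.\tag{5.3}$$

For $j=k$ the same holds with first term $3u$.

Let $0<j<K$. Moving $x_j$ to $\bar x=(2x_{j-1}+x_{j+1})/3$ lowers the cost of the two adjacent chords by $3|x_j-\bar x|^2/2^j$. By optimality, this is at most the sum of four terms $|A^{j-1}|$, $|A^j|$. Hence, with $w_i=2^{i/3}+2^{11i/12}$,

$$|x_j|\le\tfrac23|x_{j-1}|+\tfrac13|x_{j+1}|+C\sqrt\kappa\,(|x_{j-1}|+|x_j|+|x_{j+1}|)+C\ell w_{j-k}.$$

One checks that $\frac23w_{i-1}+\frac13w_{i+1}\le0.99w_i$ and that $|x_0|\le2\ell w_{-k}$. Consider the index $j$ maximizing $|x_j|/w_{j-k}$. For small $\kappa$ we conclude that

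$$|x_j|\le C\ell w_{j-k},\qquad0\le j\le K.\tag{5.4}$$

By (3.5), the endpoints $y,y'$ of the highway satisfy $|y|,|y'|\le C\sqrt\kappa\,\ell$ in these coordinates. Compare $\gamma$ on $[2^{k-J},2^{k+J}]$ with a competitor built as follows. It goes from $x_{k-J}$ to $y$, follows the highway, and goes from $y'$ to $x_{k+J}$. On the first and last parts it visits the chord at each dyadic time and uses geodesics in between.

By (5.3) and (5.4), the excesses of both paths in the slabs $j\ne k$ total at most $C(J)\kappa u$ in absolute value. The competitor's chord from $x_{k-J}$ to $y$ and the chord of the highway together cost at most $C(2^{-2J/3}+\kappa)u$. The cost of its last chord exceeds that of the chords of $\gamma$ after slab $k$ by at most

$$\frac{|x_{k+J}-y'|^2-|x_{k+J}-x_{k+1}|^2}{(2^J-2)t}\le C2^{-J/12}u.$$

So the excess of $\gamma$ in slab $k$ is at least $(1-C2^{-J/12}-C(J)\kappa)u$. Its penalty in the coordinates of $v$ is at most $C\kappa u$. Choose $J$ large and then $\kappa$ small. The piece of $\gamma$ in slab $k$ then has $e>0.9u$, and the definition of $H_t(u)$ completes the proof. □

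Define the closed set

$$\mathcal Z_n=\mathbb R^d\setminus\bigcup\{B(v,r_k/2):\ v\in\mathbb R^d,\ k\in\mathcal K,\ k\ge n,\ E(k,v)\text{ holds}\},$$

where the balls are open. Its law is translation invariant. A *continuum* will mean a compact connected set with more than one point, and $\mathcal H^s$ denotes Hausdorff measure.

PROPOSITION 5.1. *There is $\delta>0$ such that almost surely, for every $n$, $\dim\mathcal Z_n\le d-\delta$ and every continuum in $\mathcal Z_n$ has positive $\mathcal H^{1+\delta}$ measure.*

The proof combines a deterministic lemma with a locality estimate.

5.2. *Sets with many holes.* Let $\rho_1>\rho_2>\cdots$ be powers of two with $N^3\le\rho_i/\rho_{i+1}\le N^6$. Cubes of *level* $i$ are the half-open dyadic cubes of side $\rho_i$. Given a compact set $\mathcal Z$, call such a cube *blocked* if every segment of length $\rho_i$ lying within distance $3\rho_i$ of it contains a point at distance at least $\rho_i/N$ from $\mathcal Z$.

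LEMMA 5.2. *Let $\alpha>0$ and $N\ge N_0(\alpha,d)$. Suppose that, for all large $n$, every point of $\mathcal Z$ lies in at least $\alpha n$ blocked cubes of level at most $n$. Then, for some $\delta=\delta(\alpha,N,d)>0$, $\dim\mathcal Z\le d-\delta$ and every continuum in $\mathcal Z$ has positive $\mathcal H^{1+\delta}$ measure.*

PROOF. A blocked cube has a child disjoint from $\mathcal Z$. Start with Lebesgue measure on the cubes of level 1 that meet $\mathcal Z$. At each level share the mass equally among the children, omitting one such child in each blocked cube. A cube of level $n+1$ meeting $\mathcal Z$ then has mass at least $\rho_{n+1}^d(1+N^{-6d})^{\alpha n}$. Since $\rho_n\ge cN^{-6n}$, this bounds the number of such cubes by $C\rho_{n+1}^{-(d-\delta)}$, which gives the first claim.

For the second claim we use two standard facts about a continuum $K$.

- If $x\in K$ and $K\not\subset B(x,\rho)$, then $K$ has a subcontinuum in $\bar B(x,\rho)$ joining $x$ to the boundary sphere. For $\rho=\rho_i$ we call it a *piece of level $i$* based at $x$.
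- If $\chi$ is continuous on $K$ and takes the values $s<s'$, then $\chi^{-1}[s,s']$ contains a continuum on which both values are taken.

Let $K\subset\mathcal Z$ be a piece of level $i$ based at $x$, and let $y\in K$ satisfy $|x-y|=\rho_i$. For $w\in K$, let $\chi(w)$ be the infimal length of a polygon from $x$ to $w$ with vertices in $K$ and sides at most $2\rho_{i+1}$. Then $|\chi(w)-\chi(w')|\le|w-w'|$ whenever $|w-w'|\le2\rho_{i+1}$.

Always $\chi(y)\ge\rho_i$. Suppose that $K$ meets a blocked cube of level $i$. Then $[x,y]$ contains a point at distance at least $\rho_i/(2N)$ from all these polygons. Considering where a polygon crosses the hyperplane orthogonal to $[x,y]$ at that point, we get

$$\chi(y)\ge\rho_i\sqrt{1+N^{-2}}\ge\rho_i\big(1+1/(3N^2)\big).$$

Put $\varepsilon=N^{-3}$. In $[0,\chi(y)]$ choose at least $(1-2\varepsilon)\chi(y)/\rho_{i+1}$ intervals of length $\rho_{i+1}$, separated by gaps $\varepsilon\rho_{i+1}$. By the two facts, the preimage of each interval contains a piece of level $i+1$. These pieces are at mutual distance at least $\varepsilon\rho_{i+1}$.

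Start from any piece in the given continuum, iterate this construction, and share mass equally among the children of each piece. Each piece of level $n+1$ then has mass at most

$$C\rho_{n+1}(1-2N^{-3})^{-n}\big(1+1/(3N^2)\big)^{-\alpha n}\le C\rho_{n+1}^{1+\delta}.$$

By the separation, a ball of radius $\rho_n$ meets boundedly many pieces of level $n$. The ratios $\rho_n/\rho_{n+1}$ are bounded, so the mass distribution principle gives the claim. □

5.3. *Holes on many scales.* Let $E_h(k,v)$ consist of those conditions of $E(k,v)$ that concern slabs with $|j-k|\le h$.

LEMMA 5.3. *Let $h$ be large. Resampling $\mathcal P$ outside the cone $\{(x,s):|x-vs|\le2^{3h}r_ks\}$ changes the indicator of $E_h(k,v)$ with probability at most $2^{-ph/2}$.*

PROOF. We may take $v=0$. Fix $j$ with $|j-k|\le h$, and view slab $j$ as $(0,s]$ with $s=2^j$. Put

$$\theta=\kappa2^{-|j-k|},\qquad\Lambda=4^h\sigma(2^k),\qquad B^2=\Lambda s/\theta.$$

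By Lemma 3.1 and Proposition 3.1, $\varepsilon:=\mathbb P(X_s(\theta/2)>\Lambda/2)\le C2^{(d-p)h}$.

Suppose that $X_s(\theta/2)\le\Lambda/2$. Then $|A_s(z)|\le\theta|z|^2/s$ for $|z|\ge B$, so such $z$ play no role in the conditions on this slab. For $|z|<B$, the conditions involve only paths with excess at least $-\Lambda$. These have weight at least $-3B^2/s$.

Suppose that one of these paths collects a point at a position $w$ with $|w|>10B$. Then its part up to that point, or its part from that point on, has weight at least $-2B^2/s$. By time reversal it suffices to bound the probability of the first case.

Stop at the earliest point of $\mathcal P$ with $|w|>10B$ that can be reached with such a weight from some $|x|\le B$. There are finitely many such points, by (3.2). Continue by a geodesic to $(w,s)$. By (3.1), this loses at most $4\sigma(s)\le B^2/s$ with conditional probability at least $1/2$. In that case

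$$A_s(x,w)\ge\frac{|x-w|^2-3B^2}s\ge\frac{|x|^2+|w|^2}{2s}+\Lambda.$$

So the first case has probability at most $2\varepsilon$.

Thus, outside an event of probability $5\varepsilon$, all relevant paths collect only points within distance $10B$ of the axis. These points lie in the cone, because $10B/s\le C4^hr_k$. If this holds both before and after the resampling, the conditions on the slab have the same truth value. Summing over $j$ and over the two environments proves the lemma. □

PROOF OF PROPOSITION 5.1. Let $h$ be a large constant, $N=2^{5h}$ and $\nu=p/7$. Take the sequence $(k_l)$ of Proposition 4.2(ii) with $H=100h$, so that $k_l\le600hl/a$ for large $l$. Let $\rho(k)$ be the power of two in $(Nr_k/8,Nr_k/4]$.

By Proposition 3.1, $\rho(k_l)/\rho(k_{l+1})\ge N^3$. So the $\rho(k_l)$ can be embedded in a sequence $(\rho_i)$ as in Section 5.2. Since $r_k\ge2^{-k/2}$, the index of $\rho(k_l)$ is at most $20l/a+C$.

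Let $\mathcal Z$ be the intersection of $\mathcal Z_n$ with a closed ball, and discard the finitely many $k_l<n$. We show that a.s., for all large $l$, every point of the ball lies in at least $l/2$ blocked cubes with sides among $\rho(k_1),\dots,\rho(k_l)$. Lemma 5.2 then applies with $\alpha=a/50$, which does not depend on $h$.

Consider a cube of side $\rho(k)$. For each segment in the definition of a blocked cube, move its endpoints by at most $r_k/4$ to a fixed grid of mesh $cr_k$. On the resulting segment mark $2^h$ equally spaced points, called *candidates*. In total there are at most $(CN)^{2d}2^h\le2^{12dh}$ candidates. The cube is blocked if each rounded segment has a candidate $v$ for which $E(k,v)$ holds.

Say that the cube has a *near failure* if on some rounded segment $E_h(k,v)$ fails for every candidate. The cones of Lemma 5.3 around the candidates of one segment are disjoint. Resampling outside each cone, independently for different candidates, therefore gives independent events. By (5.2), a near failure has probability at most

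$$2^{12dh}\big[(1-c)^{2^h}+2^{-ph/2}\big]\le2^{-\nu h}.$$

For $|j-k|>h$, say that the cube has a *far failure at $j$* if the condition on slab $j$ fails for some candidate. By (5.1) this has probability at most $2^{-\nu|j-k|}$. A cube with no failure is blocked.

Now fix nested cubes of sides $\rho(k_1),\dots,\rho(k_l)$. Their near failures depend on disjoint sets of slabs. So the probability of at least $l/4$ near failures is at most $2^l2^{-\nu hl/4}$.

Let $D_j$ be the largest $|j-k_i|$ such that the $i$th cube has a far failure at $j$, with $D_j=0$ if there is none. The $D_j$ are independent, and

$$\mathbb E\,2^{\nu\sum_jD_j/2}\le\exp\Big(\sum_{i\le l}\ \sum_{j:|j-k_i|>h}2^{-\nu|j-k_i|/2}\Big)\le e^l.$$

At most $2D_j/h$ of the cubes have a far failure at $j$. If $l/4$ of them have far failures, then $\sum_jD_j\ge hl/8$. This has probability at most $e^l2^{-\nu hl/16}$.

The ball meets at most $C2^{dk_l/2}\le C2^{300dhl/a}$ cubes of side $\rho(k_l)$. We chose $p$ large, so that $\nu/16\ge300d/a+1$. A union bound and the Borel–Cantelli lemma finish the proof. □

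**6. Proofs of the results on the interface.** By Proposition 3.1, Lemma 3.1 and Borel–Cantelli, the following holds a.s. for all large integers $n$. For all integers $0\le s<s'\le n$ and all $x,y$,

$$\Big|T(x,s;y,s')+\frac{|x-y|^2}{s'-s}\Big|\le n^{3/4}+\frac{|x|^2+|y|^2}{n^2}.\tag{6.1}$$

LEMMA 6.1. *Let $\mathcal C\subset\mathcal R$ be compact. Almost surely there are finite $s_0$ and $C'$ such that every optimal path $\gamma$ to $(y,n)$, with $n\ge s_0$ and $y/n\in\mathcal C$, satisfies $|\gamma(1)|\le C'$ and*

$$|\gamma(s)/s-y/n|\le C's^{-1/8}\qquad\text{for all integers }s\in[s_0,n].$$

PROOF. Constants here may depend on $\mathcal C$ and on the initial condition. Let $\mathcal C'\subset\mathcal R$ be a compact neighborhood of $\mathcal C$. For $v\in\mathcal C'$ and $x\in\mathcal S$ we have $\varphi(x)+2v\cdot x\le C-c|x|$.

Let $s$ be large, with $\gamma(s)/s\in\mathcal C'$. The restriction of $\gamma$ to $[0,s]$ is optimal. Comparing its seed with a fixed seed and using (6.1) gives $|\gamma(0)|\le Cs^{3/4}$.

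A deviation of size $D$ from the chord at an integer time costs at least $4D^2/s$. So (6.1) also gives $D\le Cs^{7/8}$. Hence $|\gamma(s')/s'-\gamma(s)/s|\le Cs^{-1/8}$ for integers $s'\in[s/3,s]$.

Start from $s=n$ and halve repeatedly. The errors are summable, so the direction stays in $\mathcal C'$ down to a large $s_0$, and the stated bound follows. The deviation bound at time $s_0$ controls $\gamma(1)$. □

PROOF OF THEOREM 1. (a) Let $v\in\Sigma$, and let $O$ be a small ball around $v$. No type wins $v$ and there are finitely many types. So there are two types each of which has optimal paths to $nO\times\{n\}$ for infinitely many $n$.

By Lemma 6.1, for every large $s$ both types occupy points within distance $o(s)$ of $sO$ at time $s$. The segment joining two such points is covered by the closed sets $\Gamma_s^i$, so it meets $I_s$. Since $O$ is arbitrarily small, (a) follows.

(b), (c) Almost surely the optimal seed for each point of $\mathcal P$ at positive time is unique. Indeed, different sequences of collected points give different values because the weights have a density. The same sequence gives different values for different seeds because its first position has a density. Hence optimal paths that collect a common point have the same type.

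Let $\mathcal C\subset\mathcal R$ be compact and let $n_0$ be large. Suppose that $k\ge n_0$, that $E(k,v)$ holds, and that $O=B(v,r_k/2)\cap\operatorname{int}\mathcal C$ is nonempty. By Lemma 6.1, all optimal paths to $nO\times\{n\}$ with $n$ large satisfy the hypotheses of Lemma 5.1, with $K=\lfloor\log_2n\rfloor$. So they all have the same type, and this type wins every direction in $O$. Therefore

$$\Sigma\cap\operatorname{int}\mathcal C\subset\mathcal Z_{n_0}.\tag{6.2}$$

Both claims now follow from Proposition 5.1.

(d) Choose a two-dimensional affine plane through points of two different sectors in $O$. Every nearby parallel plane $\Pi$ also meets both sectors in $O$. So $\Sigma$ disconnects the planar domain $O\cap\Pi$.

A $\sigma$-compact set containing no continuum has topological dimension at most zero, and such a set cannot disconnect a planar domain [19, Chapters II and IV]. Thus $\Sigma\cap O\cap\Pi$ contains a continuum. By (6.2) and Proposition 5.1, it has positive $\mathcal H^{1+\delta}$ measure.

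For $d=2$ this is the claim. For $d>2$, use the slicing inequality [25, Theorem 7.7]. It bounds the upper integral of $\mathcal H^{1+\delta}(\Sigma\cap O\cap\Pi)$ over parallel planes by $C\mathcal H^{d-1+\delta}(\Sigma\cap O)$. The latter is therefore positive. □

PROOF OF THEOREM 2. (a) We have

$$\sup_x\{\varphi_{\rm valley}(x)-|v-x|^2\}=\max_i|v-v_i|^2-|v|^2.$$

If $v_i$ is the unique farthest vertex from $v$, the unique maximizer is $x=v-v_i$. It lies in the interior of the cone of type $i$. By (6.1), for directions near $v$ and large $n$, the optimal seeds divided by $n$ are near this maximizer. So type $i$ wins $v$.

Any other $v$ lies in the closure of two of these open polyhedra, so no type wins it. The segment argument of Theorem 1(a) shows that it is a limit of points of $I_n/n$.

(c) A vector $v$ lies in $\mathcal R$ if and only if $v\cdot x<\max_iv_i\cdot x$ for all $x\ne0$. That is, $\mathcal R=\Delta$. Each $\mathcal Z_n$ is stationary and Lebesgue null, so (6.2) gives $\mathbb P(v\in\Sigma)=0$ for every $v$. The sectors are open, so the functions $P_i(v)=\mathbb P(v\in V_i)$ are continuous on $\Delta$ and sum to 1.

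As in [13], we differentiate with respect to a shift of the initial condition. Let

$$h_n(v)=n^{-1}\max_{x\in\mathcal S}\{\varphi_{\rm peak}(x+nv)+T(x,0;0,n)\}.$$

The functions $h_n$ are uniformly Lipschitz. For a.e. $v$ we have $\nabla h_n(v)=-2v_{i_n(v)}$, where $i_n(v)$ is the index attaining the minimum in $\varphi_{\rm peak}$ at the maximizing seed.

The pair $(\mathcal S,\mathcal P)$ is translation invariant in law. So $i_n(v)$ has the law of the type occupying $nv$ at time $n$, and

$$\mathbb E\nabla h_n(v)\to-2\sum_iP_i(v)v_i\qquad\text{for a.e. }v\in\Delta.$$

On the other hand, (6.1) shows that a.s. $h_n(v)\to-|v|^2$ uniformly on $\Delta$. Hence $\nabla h_n\to-2v$ weakly, and bounded convergence lets us take expectations. Thus $\sum_iP_i(v)v_i=v$ for a.e. $v\in\Delta$, and by continuity for every $v\in\Delta$. This proves (c).

(b) By (c), $\mathbb P(V_i\cap\Delta\ne\emptyset)\ge\sup_{v\in\Delta}P_i(v)=1$. Now apply Theorem 1(b) and (d) with $O=\Delta$. □
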